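# Generic two-parameter families of vector fields on the sphere are structurally stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold conjectured that a generic finite-parameter family of vector fields on $S^2$ is weakly structurally stable. We prove the conjecture for two parameters, globally over an arbitrary compact base.

## 1. Introduction

Let $B$ be a compact smooth surface, possibly with boundary. A *family* $V=\{v_b\}$ is a $C^\infty$ vector field on $S^2$ depending smoothly on $b\in B$. Families carry the $C^\infty$ topology. Two families are *weakly equivalent* if there is a homeomorphism $h$ of $B$ such that $v_b$ and $w_{h(b)}$ are orbitally topologically equivalent for every $b$. A family is *structurally stable* if it is weakly equivalent to all nearby families.

Arnold conjectured that generic families with any finite number of parameters are structurally stable, both locally and globally [AAIS, §I.3.2.8]. The following was known.

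- **One parameter.** Generic germs of families are stable [So, MP, IS, GIS, St]. The conjugacy cannot be required to depend continuously on the parameter [MP].
- **Three parameters.** There are open sets of families that are unstable for slight refinements of weak equivalence [IKS, GKS].
- **Two parameters.** Stability was conjectured in [IKS], for the finer "moderate" equivalence. The question is listed as open in [GK] and, for weak equivalence, in [GIS] and [D] (2026). It was settled only for particular classes of germs, such as those in [I] and [D]. The latter paper uses the large bifurcation supports of Goncharuk and Ilyashenko [GI].

We solve the two-parameter problem for weak equivalence, including its global form.

**Theorem.** *There is a residual set of families $V$ with the following property. For every smooth path of families $V_t=\{v_{t,b}\}$ with $V_0=V$, there is an isotopy $h_t$ of $B$, defined for small $|t|$ and with $h_0=\mathrm{id}$, such that $v_{t,h_t(b)}$ is orbitally topologically equivalent to $v_{0,b}$ for all $b\in B$.*

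*Consequently, structurally stable two-parameter families form an open dense set.*

To deduce the last sentence, let $W_n\to V$. Pass to a subsequence with $\|W_n-V\|_{C^n}\le 2^{-n^2}$. If $\chi$ is a bump function on $(-1,1)$ with $\chi(0)=1$, then

$$V_t=V+\sum_n\chi\big(2^{n+2}(t-2^{-n})\big)(W_n-V)\tag{1}$$

is a smooth path through this subsequence. So its late terms are equivalent to $V$, by homeomorphisms tending to the identity. Hence $V$ is structurally stable, and so is its germ at every point. Stability is an open property by definition.

Since the space of families is separable, an open dense set of them splits into countably many classes. Thus generic two-parameter families have no numerical or functional moduli of weak equivalence. We make no claim about moderate equivalence.

The difficulty is that bifurcation diagrams contain infinitely many curves of "sparkling" separatrix connections [MP], and these curves may cross infinitely often. We show that the whole pattern moves by an isotopy. Sections 3–5 do this near each parameter value, and Section 6 glues the local isotopies. The codimension-two polycycles and their limit cycles are classical (see [KS, R]). We derive what we need about them, because we must also follow separatrices arriving from outside.

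## 2. Preliminaries

### 2.1. Conventions and cited results

A *separatrix* is an orbit bounding a hyperbolic sector. At a triple point (see F3) we also count both halves of the strong manifold. Outgoing separatrices are *unstable* and incoming ones are *stable*. A *connection* is an orbit that is both. A *loop* is a connection from a hyperbolic saddle to itself.

A *trace* is an intersection of a separatrix with a transversal. *Sinks* and *sources* are hyperbolic attracting and repelling points or cycles. The letter $\mu$ denotes a finite-dimensional parameter near $0$. Neighborhoods are shrunk without comment.

**F1** ([MV], [R]). Let $\lambda$ be the modulus of the ratio of the negative to the positive eigenvalue of a saddle. In coordinates vanishing on the separatrices, the transition past the saddle is
$$D(x,\mu)=x^{\lambda(\mu)}\big(A(\mu)+R(x,\mu)\big).$$
Here $A>0$ is smooth, and $(x\partial_x)^i\partial_\mu^jR=O(x^c)$ for $i+|j|\le2$ and some $c>0$. The inverse map has the same form. In particular,
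$$xD'/D=\lambda+O(x^c),\qquad xD''/D'=\lambda-1+O(x^c),\qquad \partial_\mu D=O(D|\ln x|).$$
A loop is attracting if $\lambda>1$, repelling if $\lambda<1$, and *neutral* if $\lambda=1$.

**F2** ([IY1]). For every finite $k$, an unfolding of a saddle-node is, up to time reversal, $C^k$ orbitally equivalent to
$$\dot x=\frac{x^2+p(\mu)}{1+a(\mu)x},\qquad \dot y=-y.$$
With this time direction we call the saddle-node *attracting*. For $p>0$ the transition from $x=-\delta$ to $x=\delta$ is $y\mapsto\kappa(\mu)y$. The factor $\kappa$ and its first derivatives tend to $0$ as $p\to0$.

**F3** ([AAIS], [K]). The non-hyperbolic singular points in generic two-parameter families are saddle-nodes, weak foci of order one or two, nondegenerate Bogdanov–Takens cusps, and triple points. A triple point has one zero eigenvalue and a cubic leading term on the center manifold.

Transversal unfoldings have the following descriptions in suitable coordinates $(p,q)$, continuously in any further parameters.

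- Near a triple point or a triple cycle, degeneracies correspond to multiple roots of $x^3+px+q$.
- Near a weak focus of order two, they correspond to multiple roots $x\ge 0$ of $x(x^4+px^2+q)$.
- Near a cusp, there is a saddle-node for $p=0$, $q\neq 0$. A weak focus of order one and a non-neutral loop occur on two continuous graphs over $p\le0$, which meet only at the origin. There are no other local degeneracies.

**F4** ([ALGM], [F]; see [GI, §3.2]). Consider fields with finitely many cycles and with singular points of finite multiplicity. Draw a closed transversal around each attracting or repelling point, and on each side of a cycle or polycycle that has a return map. The *LMF graph* consists of these transversals, the singular points, the cycles, and the separatrices truncated at the transversals. (Elliptic sectors will not occur.) Fields with isotopic oriented labelled LMF graphs are orbitally topologically equivalent.

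**F5** (Oversteegen–Tymchatyn [OT]). An isotopy of a compact connected subset of the plane, starting at the identity, extends to an isotopy of the plane starting at the identity.

### 2.2. Double cycles

The next lemma is a finitely smooth, multiparameter form of the embedding theorem of [IY2], as used in [GIS].

**Lemma 1.** *Let $C^-$ and $C^+$ be closed transversals on the attracting and repelling sides of a double cycle. For every $k$ there are a function $p(\mu)$ and coordinates $\theta\in\mathbb R/\mathbb Z$ on $C^\pm$, jointly $C^k$ in the point and in $\mu\in\{p\ge0\}$, with these properties. The cycle is double for $p=0$ and disappears for $p>0$. For $p>0$ the transition $C^-\to C^+$ is $\theta\mapsto\theta+p^{-1/2}$. For $p=0$ the coordinates are determined by the field up to rotations.*

*Proof.* By Malgrange preparation, the return map is $P(x)=x+QU$, where $Q=x^2+p$ and $U>0$ is smooth. The operator
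$$\Lambda w(x)=\int_x^{P(x)}\frac{w}{Q}=U\int_0^1\frac{w(x+sQU)\,ds}{1+2sxU+s^2QU^2}$$
preserves smooth functions. Modulo $Q^{j+1}$, it multiplies $Q^jf$ by a nonvanishing function. So for every $N$ there is a smooth $w>0$ such that $R=\Lambda w-1$ is divisible by $Q^N$.

Write $R=R^-+R^+$ with $R^-=\chi(x/\sqrt p)R$, where $\chi$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Derivatives of $R^\pm$ of order at most $k$ are $O(Q^{N-k})$. For $p>0$ the function
$$T(x)=\int_{-\delta}^x\frac wQ+\sum_{n\ge0}R^-(P^nx)-\sum_{n\ge1}R^+(P^{-n}x)$$
satisfies $T\circ P=T+1$.

Near $x=-\delta$ only the first sum is present. As long as $x_n=P^nx\le\sqrt p$, we have $n=O(Q(x_n)^{-1/2})$. Hence $Q(x_n)=O(n^{-2})$ and $P'(x_n)=1+O(1/n)$. The derivatives of $x_n$ of order at most $k$ therefore grow at most like a power of $n$ that does not depend on $N$. For large $N$ the sum converges in $C^k$, uniformly in $p\ge0$. The second sum is treated in the same way near $x=\delta$.

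Finally, $\int_{-\delta}^\delta w/Q=c(\mu)p^{-1/2}+(\text{smooth})$, with $c>0$ smooth. Use $-T$ on $C^-$ and $cp^{-1/2}-T$ on $C^+$, and replace $p$ by $p/c^2$. For $p=0$ we have $T(x)-T(y)=\lim (x_n-y_n)/(y_{n+1}-y_n)$ on the attracting side, and similarly on the other side. This gives the last assertion. ∎

Let $\alpha_i$ be the unstable traces on $C^-$ and $\beta_j$ the stable traces on $C^+$. Following [MP], a *synchronization* is an equality $\beta_j-\alpha_i=\beta_{j'}-\alpha_{i'}$ with $(i,j)\ne(i',j')$.

### 2.3. Generic families

A *degeneracy* is a non-hyperbolic singular point, a multiple cycle, or a connection. Saddle-nodes, weak foci of order one, double cycles and connections have *weight* 1. The other points in F3 and triple cycles have weight 2. The weight of a field is the sum of these weights, plus 1 for each neutral loop and each synchronization.

Each unit of weight corresponds to one *defining function*. If a defining function makes sense only on the zero set of another, we extend it arbitrarily.

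Call a family *generic* if it satisfies the following conditions.

- **G1.** Only the degeneracies just listed occur. The weight is at most 2 on $B$ and at most 1 on $\partial B$. The defining functions have independent differentials on $B$, respectively on $\partial B$.
- **G2.** A neutral loop has $A\ne1$. In a polycycle with two vertices, every saddle has $\lambda\ne1$. If both vertices are saddles, then $\lambda_1\lambda_2\ne1$.
- **G3.** The general position condition of §4.3 holds.

**Lemma 2.** *Generic families form a residual set.*

*Proof.* F3 gives the list of singular points. Every other requirement says that the family is transversal to a set $\mathcal Y$ of fields, or misses it for dimensional reasons. Here $\mathcal Y$ is the set on which a given finite collection of degeneracies and equalities persists near a given position. To exclude weight at least 3, it suffices to use minimal collections of such weight and cycles of multiplicity at least 4.

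Each $\mathcal Y$ is locally closed. Countably many suffice, because the space of fields with finitely many marked points is second countable. In every finite-parameter family, $\mathcal Y$ is given by $C^k$ equations with $k$ arbitrarily large. They may involve auxiliary unknowns, such as the position of a cycle.

These equations become independent after finitely many perturbations $\sum s_iZ_i$ are added to the family. Indeed, the following quantities can be varied in this order, each without affecting the earlier ones:

1. the jets at singular points;
2. the jets of return maps of multiple cycles;
3. the splittings of connections, and the coefficient $A$;
4. the traces $\alpha_i,\beta_j$.

For 2–4, use perturbations in disjoint flow boxes on the orbits concerned. A minimal collection contains at most two synchronizations, and two distinct synchronizations are non-proportional linear relations among the traces. Independence for G3 is checked in §4.3.

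By Sard's theorem, transversality along any closed set of fields contained in $\mathcal Y$ is a dense property. It is also open. Otherwise non-transversal families converging to a transversal one could be placed on a path (1), contradicting continuity of the equations and their differentials in this three-parameter family. Baire's theorem completes the proof. ∎

### 2.4. Components

Let $v$ belong to a generic family. Consider the directed graph whose vertices are the singular points with a hyperbolic sector and whose edges are the orbits joining them. In a simple directed cycle, each edge is a connection or has an end inside the parabolic sector of a saddle-node. Each saddle-node accounts for at most one such end. So the cycle has at most two edges.

The maximal connected unions of directed cycles are therefore as follows.

*Weight 1:*

- a non-neutral loop;
- a homoclinic curve of a saddle-node passing through the interior of its parabolic sector.

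*Weight 2:*

- a neutral loop;
- a *saddle-node loop*, in which the central separatrix is also a strong separatrix;
- a cycle through two saddle-nodes, both attracting or both repelling;
- an *apple*: up to time reversal, the central separatrix of an attracting saddle-node goes to a saddle, and one or both unstable separatrices of the saddle return to the parabolic sector;
- a *lune* or a *heart*: two saddles joined cyclically, with the hyperbolic sectors at the two corners on the same side or on opposite sides of the cycle;
- an *eight*: two loops of one saddle.

None of these is accumulated by cycles of $v$. On a side without a return map, nearby orbits leave or are absorbed by a saddle-node. On a side with a return map $P$, the ratio $P(x)/x$ tends to $0$, $\infty$ or $A\ne1$, by F1, F2 and G2. Hence $v$ has finitely many cycles. The sets above, the remaining singular points and the cycles are the *components* of $v$.

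There is no closed chain of components joined by orbits lying outside the components. Indeed, an orbit that tends to an attracting or repelling point, or spirals to a cycle or polycycle, crosses a closed transversal disjoint from the components. On the sphere a chain cannot cross back. Any other closed chain would give a directed cycle in the graph.

By [C], for each linear order of the components compatible with the flow, there is a smooth Lyapunov function $L$ realizing that order. It is constant on components and strictly decreases along other orbits. Its regular levels remain transversal to nearby fields. All singular points, cycles and polycycles of nearby fields lie near the components.

### 2.5. Admissible isotopies

Fix a generic $V$ and a path $V_t$, extended smoothly past $\partial B$. An *isotopy* of a subset of $B$ is a continuous family of embeddings $h_t$, for small $|t|$, with $h_0=\mathrm{id}$. It is *admissible* if along every path $t\mapsto(t,h_t(b))$ the degeneracies move continuously and keep their types, and no new ones appear. In particular, a neutral loop must stay neutral.

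Sections 3–5 list all degeneracies of all $v_{t,b}$ for small $t$. The lists show that the only polycycles, apart from continuations of those in §2.4, are non-neutral loops and homoclinic curves of saddle-nodes.

**Lemma 3.** *Along such a path the topological type of the field is constant.*

*Proof.* Fix $t_0$. Cycles of the fields with $t\to t_0$ can accumulate only on a singular point, a cycle or a polycycle [R, §2.1]. A persistent singular point of one of our types has a uniform neighborhood without cycles. A cycle of constant multiplicity has a uniform neighborhood without other cycles. The argument of §2.4 applies uniformly to a persistent polycycle. So the cycles are finite in number and move continuously.

The closed transversals chosen in F4 at $t_0$ therefore serve for nearby $t$. A separatrix that is not a connection crosses one of them, or ends inside the parabolic sector of a saddle-node. Both properties persist. Thus the LMF graph moves by an isotopy, and F4 applies. ∎

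It remains to construct an admissible isotopy of $B$. We first prove the local statement.

**Proposition.** *Every point of $B$ has a neighborhood with an admissible isotopy.*

Place the point at the origin and write $\mu=(t,p,q)$. By G1, the defining functions at the origin may be used as coordinates $p$, or $p$ and $q$. A *wall* is a surface in $\mu$-space on which a degeneracy occurs. For weight 0 the identity is admissible.

A *stack* is a compact set $\mathcal G$ of continuous functions $g(t,r)$ on a rectangle such that, for $g,g'\in\mathcal G$ and each $r$, the equality $g(t,r)=g'(t,r)$ holds for all $t$ or for none.

**Lemma 4.** *For every stack there is an isotopy $(r,z)\mapsto(r,H_t(r,z))$ that takes the graph of $g(0,\cdot)$ to the graph of $g(t,\cdot)$ for all $g\in\mathcal G$. On one line $r=r_0$ we may prescribe any isotopy $k_t$ with this property.*

*Proof.* For fixed $(t,r)$, the map $g(0,r)\mapsto g(t,r)$ is an increasing bijection between compact sets. Extend it affinely over the bounded gaps and by translations over the two unbounded ones. A limit of pairs of consecutive values is a pair of equal or consecutive values, so compactness of $\mathcal G$ gives joint continuity. To prescribe $k_t$, apply this construction to the functions $k_t^{-1}\circ g$ and compose the result with $k_t$. ∎

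## 3. One degeneracy of weight one

Let $d$ be a degeneracy of weight 1 other than a neutral loop, with defining function $p$. For a connection, $p$ is the signed distance between its two traces. Choose the sign so that for $p>0$ a saddle-node or double cycle disappears, and a loop breaks without producing a cycle.

A *phase* is a function $\tau$ on $\{p>0\}$ whose level sets are graphs $p=e(\tau;t,q)$, where $e\in C^1$, $\partial_\tau e<0$, and $e$ and its first derivatives tend uniformly to $0$ as $\tau\to\infty$.

Call $d$ *emitting* if it is a double cycle or a repelling loop. Call it *absorbing* if it is a double cycle or an attracting loop.

**Lemma 5.** *Let $d$ be emitting, and let $C$ be a closed transversal on its repelling side. Suppose no other degeneracy lies upstream of $d$. For $p>0$ the unstable traces on $C$ are the points $\alpha_i(\mu)+\tau(\mu)$, where $\tau$ is a phase and the $\alpha_i$ are $C^2$ up to $p=0$. For a loop there is one such trace, with $\alpha=0$.*

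*Proof.* For a double cycle use Lemma 1. For a loop reverse time. The return map becomes $P(x)=-p+D(x)$, with $D'\le\frac12$ and $D'(0)=0$. Let $\xi(\theta,\mu)$, $0\le\theta\le1$, be the point where the orbit of $\theta\in C$ meets the section. Normalize so that $\partial_\theta\xi<0$ and $\xi(1,\mu)=P(\xi(0,\mu))$.

The separatrix passes through $\theta$ exactly when $P^n(\xi(\theta,\mu))=0$ for some $n$. Put $\tau=n+\theta$. The last nonzero iterate is $D^{-1}(p)$, which tends to $0$. By the chain rule, the $\mu$-differential of $P^n(\xi)$ is $-dp+o(1)$, and its $\theta$-derivative is negative and $o(1)$. Hence $\tau$ is a phase. ∎

Let $M$ be the sphere or a region $\{L\ge c\}$, and put $\Sigma=\partial M$. Assume that $d$ is the only degeneracy contained in $M$, and that there is no synchronization. A *guest* is an unstable separatrix that tends to the degenerate component and is not a connection.

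If $d$ is a loop or a double cycle, Lemma 5 and its time reverse show that connections in $M$ occur for $p>0$ when
$$\tau=\gamma(\mu)+n,\qquad n\in\mathbb Z.\tag{2}$$
Here $\gamma$ runs over finitely many $C^2$ functions with distinct values modulo 1. If there are any such functions, (2) defines a sequence of disjoint walls $p=e_n(t,q)$ converging in $C^1$ to $p=0$.

Define the *straightened coordinate* $r$ by $r=p$ for $p\le0$, by $r=e_n(0,0)$ on the $n$-th wall, and by affine interpolation in $p$ between walls. The slopes of its level sets tend to $0$ as $r\to0$. If there are no such walls, put $r=p$.

**Lemma 6.** *The only degeneracies in $M$ are $d$, for $p=0$, and one connection on each wall (2).*

*Let $H=\{p\le0\}$, or let $H=\{p\ge0\}$ with $d$ not emitting. Then there is a compact set $\mathcal C$ of continuous maps $a:H\to\Sigma$ with the following properties.*

1. *For $p\ne0$, the unstable traces on $\Sigma$ are the points $a(\mu)$. If $H=\{p\le0\}$, this also holds for $p=0$.*
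2. *On each level set of $r$, each $a$ is the trace of a single continuously moving separatrix. In particular, whether $a(\mu)=a'(\mu)$ depends only on $r$.*
3. *The function $a(t,0,q)$ is $C^1$. The difference $a(t,p,q)-a(t,0,q)$ tends to $0$ as $p\to0$, uniformly in $a$. So does its Lipschitz constant along the curves on which $t$ and $r$ are constant.*

*Proof.* We follow all unstable separatrices. A separatrix of a hyperbolic saddle that tends to a sink or crosses $\Sigma$ for $\mu=0$ does the same for small $\mu$, with a smooth trace. It remains to consider the guests and the separatrices belonging to $d$.

*Weak focus, or double cycle with $p\le0$.* The guests stay near $d$ and meet no saddle.

*Attracting saddle-node.* For $p\le0$ the guests tend to the node or saddle-node, and the only separatrix that leaves lies on $y=0$. For $p>0$ the guests leave at distance $O(\kappa)$ from $y=0$. If there is a homoclinic curve, all these orbits stay near it, and the cycle born from it is hyperbolic.

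*Repelling saddle-node.* There are no guests. The unstable separatrices exist for $p\le0$ and lie on the line $x=\sqrt{-p}$. Their traces are $C^1$ functions of $(t,\sqrt{-p},q)$.

*Heteroclinic connection, or repelling loop with $p\le0$.* The broken separatrix passes the saddle and follows one of its unstable separatrices at distance $D(|p|,\mu)$.

*Attracting loop.* For $p<0$ the broken separatrix and the guests tend to the new hyperbolic cycle. For $p\ge0$ extend $P(x)=-p+D(x)$ by $P(x)=-p$ for $x<0$. If $\xi$ is a trace of a guest, put $z_n=\min(P^n(\xi),0)$. Which of the alternatives $z_n=0$, $-p<z_n<0$, $z_n=-p$ holds depends only on $r$.

The broken separatrix leaves through $z=-p$. A guest that is not a connection leaves through $z=z_n$ for some $n$. Each then follows the other unstable separatrix of the saddle at distance $\widetilde D(|z|,\mu)$, where $\widetilde D$ has exponent $\lambda>1$. The $z_n$ have uniformly bounded Lipschitz constants and converge uniformly to $-p$. This gives compactness and properties 1–3.

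*Emitting $d$ with $p>0$.* The separatrices cross $C$ as in Lemma 5, and are connections in $M$ exactly on the walls (2). ∎

If the whole field has weight 1, take $M=S^2$. The isotopy that keeps $(r,q)$ fixed is admissible.

Suppose instead that the field has a double cycle with one synchronization. In (2), exactly two of the functions $\gamma=\beta_j-\alpha_i$ agree at the origin. Take their difference as $q$. Two walls then meet only at $q=0$, and they do so for all $t$. The walls and the zero function form a stack over $q$, and Lemma 4 gives an admissible isotopy.

## 4. Two degeneracies not in one component

Let $d_1,d_2$ have weight 1, with defining functions $p,q$.

### 4.1. The degeneracies share a singular point

One of them, say $d_2$, is a heteroclinic connection.

Suppose first that both are connections from a saddle $S$ to a saddle $S'$. The broken separatrices follow those of $S'$ to sinks. The only walls are $p=0$ and $q=0$, and we keep $(p,q)$ fixed.

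Otherwise, after relabelling and reversing time, $d_2$ ends at a hyperbolic saddle $S'$ not on $d_1$. The unstable separatrices of $S'$ tend to sinks. Choose $L$ and $c$ so that only $S'$ and the sinks lie below the level $c$, and apply Lemma 6 to $M=\{L\ge c\}$.

If $d_1$ is a repelling loop and $p>0$, its broken separatrix is cut off from $S'$ by the closed transversal $C$. We omit its trace. The other traces are smooth, so properties 1–3 hold for them.

Let $b$ be the trace on $\Sigma$ of the stable separatrix of $S'$ that belongs to $d_2$. A connection crosses $\Sigma$ exactly when $a=b$ for some $a\in\mathcal C$ with $a(0)=b(0)$. Normalize $q$ so that $a-b=q$ on $p=0$. By property 3, the equation has a unique solution $q=g_a(t,r)$, and $g_a(t,0)=0$.

By property 2 these solutions form a stack on each side of $r=0$. Apply Lemma 4 on both sides, with the identity on $r=0$. The resulting isotopy preserves $r$, and hence also the walls of Lemma 6. It is admissible.

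### 4.2. The degeneracies are disjoint

Merge each heteroclinic connection with its two saddles into one set. This creates no closed chain. Such a chain would have to reach the other degenerate component and leave it along orbits that are not connections. Only a double cycle permits this, and a double cycle separates the sphere.

So we may choose $L$ constant on the merged sets, with $d_1$ above $d_2$. Let $\Sigma_1$ be a regular level just below $d_1$, and $\Sigma_2$ a lower one just above $d_2$. Apply Section 3 above such a level and, with time reversed, below it. Denote the straightened coordinates by $r_1,r_2$.

We treat the four closed quadrants separately. In a given quadrant, call $d_1$ *active* if it is emitting and $p\ge0$ there. Call $d_2$ *active* if it is absorbing and $q\ge0$ there.

**Neither is active.** By Lemma 6, the stable and unstable traces on $\Sigma_1$ are close to those at $\mu=0$, which are disjoint. No connection crosses $\Sigma_1$. Since the level curves have small slopes, $(r_1,r_2)$ are coordinates. Keep them fixed.

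**Only $d_1$ is active.** For $p>0$ there are no degeneracies above $\Sigma_1$. Those below $\Sigma_1$ are determined by $r_2$. A connection crosses $\Sigma_1$ exactly when
$$\alpha_i(\mu)+\tau(\mu)=b(\mu)+n,$$
where $b$ belongs to the compact set of stable traces given by Lemma 6.

Fix $t$ and $r_2$, and write this equation as $p=e(n+b-\alpha_i;t,q)$. By property 3 and the definition of a phase, the right side is a contraction in $p$ for large $n$. We obtain continuous solutions $p=g_{i,b,n}(t,r_2)$, which tend uniformly to $0$ as $n\to\infty$.

There is no synchronization. So two solutions meet only if they have the same $i$ and $n$ and their traces $b,b'$ coincide. By property 2 this depends only on $r_2$. The solutions and the zero function thus form a stack.

Lemma 4 gives an admissible isotopy of the quadrant that preserves $r_2$. On the half-axis $q=0$ we may prescribe any admissible isotopy. The case in which only $d_2$ is active is symmetric.

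**Assembly.** At most one quadrant has both degeneracies active; it is treated in §4.3. Start with that quadrant, if it exists. On a half-axis whose nonzero coordinate belongs to an inactive degeneracy, both adjacent constructions keep that straightened coordinate fixed, so they agree. On any other half-axis, prescribe for both sides the same admissible isotopy. Take it from §4.3 if that applies, and otherwise from the adjacent quadrant in which the other coordinate is nonpositive.

### 4.3. Both degeneracies are active

By Lemma 5, there are moving unstable traces $\alpha_i+\tau_1$ on a circle $C_1\subset\Sigma_1$, and moving stable traces $\beta_j+\tau_2$ on a circle $C_2\subset\Sigma_2$. Let $\mathcal S\subset C_1$ and $\mathcal U\subset C_2$ be the continuations of the stable and unstable traces present at $\mu=0$.

Let $\varphi$ be the partially defined transition from $C_1$ to $C_2$. Its domain is empty, the whole circle, or a union of components of $C_1\setminus\mathcal S$. Each end of its graph lies in $\mathcal S\times\mathcal U$, and near an end $\varphi$ is a transition past one saddle. Different ends are different points, because two separatrices bound only one hyperbolic sector.

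Every connection other than $d_1,d_2$ involves a moving trace. So for $p,q>0$, connections occur exactly when $(\tau_1,\tau_2)$ modulo $\mathbb Z^2$ lies in the union $\mathcal A_\mu$ of the following *pieces* of the torus:
$$\theta_1+\alpha_i=s\quad(s\in\mathcal S),\qquad \theta_2+\beta_j=u\quad(u\in\mathcal U),\qquad \varphi(\theta_1+\alpha_i)=\theta_2+\beta_j.$$
We call them vertical circles, horizontal circles and curves. Circles with different labels are distinct, because there is no synchronization. Each end of a curve is a crossing of two circles.

**G3.** *At $\mu=0$, the pieces cross transversally and no three pass through one point. Two distinct crossings have the same $\theta_1$ only if they lie on one vertical circle, and the same $\theta_2$ only if they lie on one horizontal circle.*

We check the independence required in Lemma 2. Pieces through one point involve different orbits. Their equations, and the slopes of the curves, can therefore be varied independently in disjoint flow boxes. So a tangency or a triple point imposes three independent equations on the two unknowns $\theta_1,\theta_2$.

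The first coordinate of a crossing off the vertical circles satisfies $z-z'=\beta_j-\beta_{j'}$, where $z,z'$ are two of the points $u$ and $\varphi(\theta_1+\alpha_i)$. A forbidden coincidence of first coordinates gives two such relations, or one together with $\theta_1+\alpha_i=s$. These are non-proportional linear relations among independently variable quantities. Thus they impose two independent equations on the single unknown $\theta_1$. The same holds for $\theta_2$. This completes the proof of Lemma 2.

*The motion of $\mathcal A_\mu$.* Add one fixed vertical and one fixed horizontal circle, chosen so that G3 still holds. No other piece comes near an end of a curve, apart from its two circles. Hence $\mathcal A_\mu$ is a finite graph of constant combinatorial type, and its vertices are $C^1$ in $\mu$.

For $i=1,2$, let $\psi^i_\mu$ be the piecewise affine circle homeomorphism taking the $i$-th coordinates of the vertices of $\mathcal A_0$ to those of $\mathcal A_\mu$. It is well defined by G3. Lift everything to the plane, and define a homeomorphism $\zeta\mapsto\zeta(\mu)$ from $\mathcal A_0$ to $\mathcal A_\mu$ as follows.

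- On vertical and horizontal lines, use $(\psi^1_\mu,\psi^2_\mu)$.
- On a curved edge whose midpoint has $\theta_1\le\theta_2$, move the first coordinate by $\psi^1_\mu$ and stay on the corresponding edge.
- On the other curved edges, do the same with the second coordinate and $\psi^2_\mu$.

The point $\zeta(\mu)$ is Lipschitz in $\mu$, uniformly in $\zeta$. Near the end of a curve, this follows from the boundedness of $xD'$ and $\partial_\mu D$ in F1, and the same bounds for $D^{-1}$.

Take a corner $[N_1,\infty]\times[N_2,\infty]$ bounded by two distant lifts of the added circles. Let $Z$ be the part of $\mathcal A_0$ in this corner, together with the two sides at infinity. It is compact and connected. By the choice made on the curved edges, $\zeta(\mu)$ extends continuously to $Z$, acting on the sides at infinity by $\psi^1_\mu$ and $\psi^2_\mu$.

*Return to the parameter plane.* The equations $p=e_1(\tau_1;t,q)$ and $q=e_2(\tau_2;t,p)$ define a homeomorphism $E_t$ from the corner onto a neighborhood of the origin in the quadrant. Its derivatives in $\tau$ are arbitrarily small when $N_1,N_2$ are large. So for each $\zeta\in Z$ the equation
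$$(p,q)=E_t\big(\zeta(t,p,q)\big)$$
has a unique solution $f_t(\zeta)$, by the contraction principle. It is continuous in $(t,\zeta)$.

The map $f_t$ is injective, since equal solutions have the same $\mu$ and $\zeta\mapsto\zeta(\mu)$ is injective. Near the origin its image consists of the half-axes, all the walls and the added lines, with labels preserved. Extend $f_t\circ f_0^{-1}$ by F5. The boundary of the corner lies in $Z$, so we obtain an admissible isotopy of the quadrant.

## 5. One component of weight two

Suppose that all degeneracies lie in one component $K$ of weight 2, other than a synchronized double cycle. Reverse time if necessary so that no open set of orbits has its $\alpha$-limit set in $K$. The normalizations below achieve this.

Orbits leaving $K$ are then separatrices that tend to sinks. Stable separatrices of points of $K$ that do not lie in $K$ come from sources. Therefore every connection of a nearby field ends near $K$, and it either starts near $K$ or continues a guest. Once near $K$, it stays there.

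### 5.1. Cases without global connections

Near a triple cycle or a weak focus there are no saddles. A cusp has no guests, so all connections are local. At a triple point, take the nonzero eigenvalue negative. All stable separatrices of the points born from it are strong manifolds, and they come from sources. In these cases F3 and Lemma 4 give the isotopy.

For a cycle through two attracting saddle-nodes, the stable separatrices again come from sources. A closed orbit exists only for $p,q>0$, and it is hyperbolic by F2. The only walls are $p=0$ and $q=0$.

### 5.2. A lemma on return maps

In the next lemma, $\ell$ will be the trace of a stable separatrix and $\xi$ the trace of an unstable one. The return map is extended by a constant to the left of $\ell$.

**Lemma 7.** *Let $P(x,\mu)$, $x\le\delta$, be continuous and nondecreasing in $x$, with $P(x)=P(\ell)$ exactly when $x\le\ell(\mu)$. Suppose that $P$ increases with $q$ at rate at least $\frac12$, and that $\ell$ is continuous with $|\partial_q\ell|\le\frac14$. Let $\xi(\mu)\le\delta$ be continuous and nondecreasing in $q$, with $P(x)<x$ on $[\xi,\delta]$. Suppose the equations*
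$$P^n(\xi)=\ell\quad(n\ge n_0\ge1),\qquad \max_{x\ge\ell}\,(P(x)-x)=0,\qquad P(\ell)=\ell$$
*have solutions $q$. Then these are unique continuous functions $g_n$, $g_\infty$, $g^0$ of $(t,p)$, and*
$$g_n<g_{n+1}<g_\infty\le g^0,\qquad g_n\to g_\infty\ \text{locally uniformly}.$$
*On $q=g_n$ all earlier iterates of $\xi$ exceed $\ell$. Moreover:*

*(a) If $P'<1$ for $x>\ell$, then $g_\infty=g^0$ and there are no multiple fixed points.*

*(b) If $P'(\ell+)=\infty$ and $P''<0$ wherever $P'=1$, then $g_\infty<g^0$. A multiple fixed point occurs exactly on $q=g_\infty$, and it is unique and double.*

*Proof.* In each equation, the left side minus the right side is strictly increasing in $q$. This gives uniqueness and continuity.

The iterates of $\xi$ decrease to the largest fixed point of $P$. They all exceed $\ell$ exactly when $P$ has a fixed point in $[\ell,\delta]$, that is, when $q\ge g_\infty$. For $q<g_\infty$ we have $P(\ell)<\ell$, so the iterates eventually fall below $\ell$ and take the value $\ell$ at most once. This gives the inequalities and pointwise convergence. Dini's theorem makes the convergence locally uniform.

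In case (a), $P-\mathrm{id}$ is decreasing. In case (b), it increases near $\ell$ and has at most one critical point, a nondegenerate maximum. ∎

Thus $g_n$ are connection walls, $g^0$ is a loop wall, and in case (b) $g_\infty$ is a double-cycle wall. On that last wall, the separatrix through $\ell$ comes from the double cycle. Walls belonging to one stable separatrix are disjoint when they assign different pasts to it.

Two hypotheses are checked in the same way in all applications.

*Existence of solutions.* For a fixed small $\eta>0$ and much smaller $(t,p)$, we will have $P(\ell)>\ell$ at $q=\eta$, and $P(x)<x$ on $[\ell,\delta]$ at $q=-\eta$. The finitely many omitted $n$ give no walls near the origin when the guest spirals to $K$. In §5.4 and §5.5, $P=q+o(1)$ as $p\to0$, and no $n$ is omitted.

*Monotonicity of $\xi$.* For a spiralling guest, $P'$ is bounded by a constant less than 1 at $\mu=0$. The recurrence $\partial_qx_{n+1}=\partial_qP+P'\partial_qx_n$ shows that a sufficiently late trace has positive $q$-derivative. Take this trace as $\xi$.

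### 5.3. Neutral loop and saddle-node loop

*Neutral loop.* Take $A<1$ and $p=\lambda-1$. Then $P(x)=q+D(x)$, $\ell=0$, and $P'=x^p(\lambda A+O(x^c))$.

For $p\ge0$ case (a) holds. For $p<0$, the equality $P'=1$ forces $|p\ln x|\ge\mathrm{const}>0$. Then $xP''/P'=p+O(x^c)<0$, so case (b) holds. The walls of all guests, together with $g_\infty$ and $g^0$, form a stack over $p$.

*Saddle-node loop.* Take the saddle-node attracting, and use the section $y=1$ in F2. Let $w(x)=(x^2+p)/(1+ax)$. Then
$$P(x)=q+f(\Delta(x)),\qquad \Delta(x)=\exp\Big(-\int_x^{\delta_0}\frac{ds}{w(s)}\Big),$$
where $f$ is a regular transition with $f(0)=0$ and $f'>0$. Choose $\delta_0$ so that $|w'|\le\frac12$, and take $\delta\ll\delta_0$. Integrating $w'/w$ gives $\Delta'=\Delta/w=O(\Delta^{1/2})$. Also $\partial_q\Delta=O(\Delta|\ln\Delta|)$.

So $P$ is a contraction, and all cycles are hyperbolic. For $p>0$ there are no degeneracies. For $p\le0$ apply Lemma 7(a) with $\ell=\sqrt{-p}$. Extend the walls to $p>0$ independently of $p$. They form a stack over $p$, and the isotopy of Lemma 4 also preserves the wall $p=0$.

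### 5.4. Apple

Place a section across the connection, with the stable separatrix of the saddle at $x=0$. The point $y$ of the exit section of the saddle-node arrives at $x=q+f(y)$, where $f(0)=0$ and $f'>0$. For $p\le0$, every orbit entering through the parabolic side is absorbed. The only walls there are $p=0$ and $q=0$.

Let $p>0$. The guests and the returning separatrices of the saddle cross the entrance section at distinct points $y=\eta_i(\mu)$. They arrive at $\xi_i=q+f(\kappa\eta_i)$. Each equation $\xi_i=0$ defines a wall that is a graph over $(t,p)$.

Suppose the separatrix followed by points $x>0$ returns, at $\eta_+$. The return map on that side is
$$P(x)=q+f\big(\kappa(\eta_++D(x))\big).$$
If $\eta_i\le\eta_+$ and $\xi_i>0$, the orbit stays in $x>0$. If $\eta_i>\eta_+$, then for small $\delta$ all values of $P$ are less than $\xi_i$, and Lemma 7 applies. Case (a) holds for $\lambda>1$. For $\lambda<1$ we have $xP''/P'=\lambda-1+o(1)<0$, and case (b) holds.

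The side $x<0$ is symmetric. On a side whose separatrix does not return, orbits go to a sink. An orbit that changes sides cannot later hit $0$, because its intersections with a transversal are monotone.

All these walls belong to one stable separatrix, so distinct ones are disjoint for $p>0$. They tend uniformly to $q=0$ as $p\to0$. Extended by zero for $p\le0$, they form a stack.

### 5.5. Heart

For both the heart and the lune, we may assume $\lambda_1>1$ and $\lambda_1\lambda_2>1$. Let $x$ and $y$ be coordinates on sections before the saddles $S_1$ and $S_2$. They vanish on the stable separatrices, and are positive on the sides that continue along the polycycle.

For the heart, the transitions are $x=p-D_2(y)$ and $y=q-D_1(x)$. There are no guests. For $p\le0$ no orbit makes a full turn, and the only walls are $p=0$ and $q=0$.

For $p>0$ put $\rho=D_2^{-1}(p)$ and
$$P(y)=q-D_1(p-D_2(y)),\qquad 0\le y\le\rho.$$
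Extend $P$ by constants on both sides. Since $\lambda_1>1$, we have $\partial_qP=1+o(1)$. The stable separatrices are at $0$ and $\rho$, and the unstable ones arrive at $P(0)$ and $P(\rho)$. Loops occur on $q=D_1(p)$ and on $q=\rho$. These walls are disjoint, because $p^{\lambda_1}\ll p^{1/\lambda_2}$.

Lemma 7 with $\ell=0$ and $\xi=\delta$ describes the connections from $S_1$ to $S_2$. Their walls lie below the first loop wall. If $\lambda_2>1$, case (a) holds. If $\lambda_2<1$, both factors of $P'=D_1'D_2'$ decrease in $y$, and case (b) holds.

After replacing $(y,q)$ by $(-y,-q)$, Lemma 7 describes the connections from $S_2$ to $S_1$. On $[0,\rho]$ the function $P-\mathrm{id}$ is decreasing or concave, so its minimum is at $\rho$. These walls therefore decrease to the second loop wall.

All walls tend uniformly to $0$ as $p\to0$. Extended by zero, they form a stack.

### 5.6. Lune

Now $x=p+D_2(y)$ and $y=q+D_1(x)$, so
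$$P(y)=q+D_1(p+D_2(y)),\qquad \partial_qP=1+o(1).$$
The planes $p=0$ and $q=0$ are walls.

**The half-plane $p\ge0$.** For $p>0$ no orbit near $K$ reaches $x=0$. Apply Lemma 7 with $\ell=0$. Case (a) holds if $\lambda_2>1$ or $p=0$. Otherwise $P'=1$ implies $x^{\lambda_1-1}y^{\lambda_2-1}\asymp1$, and hence
$$D_2(y)/x\asymp x^{(\lambda_1\lambda_2-1)/(1-\lambda_2)}=o(1).$$
So $yP''/P'=\lambda_2-1+o(1)<0$, and case (b) holds. The walls, together with $q=0$, form a stack over $p\ge0$.

**The walls for $p\le0$.** Put $\rho=D_2^{-1}(-p)$, and set $P(y)=q$ for $y\le\rho$. Since $x\le D_2(y)$, we have $P'=O(y^{\lambda_1\lambda_2-1})$. Thus all cycles are hyperbolic. The loop of $S_1$ occurs on $q=\rho$. If there are no guests, there are no further walls.

Let there be $k\ge1$ guests. Number their successive traces $y_1>y_2>\dots$, so that $y_{n+k}=P(y_n)$, and put $x_n=p+D_2(y_n)$. There are two sequences of walls:
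$$X_n=\{y_n=\rho\},\qquad Y_n=\{y_n=0,\ q<0\}.$$
They correspond to connections ending at $S_1$ and at $S_2$. Both are graphs over $p$. By Lemma 7, the $X_n$ increase to the loop wall.

We compare their slopes in the quadrant $p,q\le0$. Below, $o(1)$ refers to $n\to\infty$ and $\mu\to0$. By F1,
$$\partial_qy_n=1+o(1),\qquad \partial_py_n=D_1'(x_{n-k})\big(\partial_px_{n-k}+o(1)\big),$$
$$\partial_px_n=1+o(1)+D_2'(y_n)\,\partial_py_n.$$
Start with a sufficiently late trace, for which $\partial_px>\frac12$. Induction gives $\partial_px_n\ge1-o(1)$. Also $\partial_p\rho<0$ and $\partial_q\rho=o(1)$. Therefore
$$-\frac{dq}{dp}\ge(1-o(1))\,D_1'(x_{m-k})\quad\text{on }X_m.\tag{3}$$

On $Y_n$ we have $|q|=D_1(x_{n-k})$, and $y_{n-k}\ge D_2^{-1}(x_{n-k})\ge|q|$ because $\lambda_1\lambda_2>1$. So at every earlier step $y_j\asymp D_1(x_{j-k})$, and
$$D_2'(y_j)D_1'(x_{j-k})=O\big(x_{j-k}^{\lambda_1\lambda_2-1}\big).$$
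The recurrence now gives $\partial_px_{n-k}=1+o(1)$. Therefore
$$-\frac{dq}{dp}=(1+o(1))\,D_1'(x_{n-k})\quad\text{on }Y_n.\tag{4}$$

By (3), $X_m$ meets $q=0$ at a single point $p_m(t)$. These points tend to $0$, since $X_m$ converges to the loop wall. At $q=0$ we have $y_n>0$ exactly when $p>p_{n-k}$. So $Y_n$ joins $(p_{n-k},0)$ to the axis $p=0$, where it meets $X_n$.

On $X_m$, inside the open quadrant, $y_n>0$ for $n\le m$ and $y_n=q<0$ for $n\ge m+k$. For $m<n<m+k$, the value $y_n$ is negative at the end $p=0$ and positive at the end $q=0$. Thus $X_m$ crosses $Y_n$ exactly when $m<n<m+k$.

Each such crossing is unique. For $p,q\le0$, wherever $P>0$ we have
$$\frac{d\ln P}{d\ln y}\ge\frac{yD_2'}{D_2}\cdot\frac{xD_1'}{D_1}\ge\mathrm{const}>1.$$
So the logarithmic distance between two guests grows geometrically. At a crossing with $m<n$, it follows that $x_{m-k}/x_{n-k}\to\infty$ as $m\to\infty$. By (3) and (4), $X_m$ is strictly steeper than $Y_n$ at every crossing. Hence there is only one, and it depends continuously on $t$.

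**The isotopy.** In the quadrant $p,q\le0$, the walls and half-axes form a connected graph whose combinatorics does not depend on $t$. Its edges accumulate only at the origin, uniformly in $t$. Move each edge affinely in $p$, or in $q$ on the axis $p=0$, and extend by F5.

In the quadrant $p\le0\le q$, reparametrize $p$ so that the isotopy just constructed is the identity on $q=0$. Then the points $p_n$ are constant. The functions $0$, the loop wall and the positive parts of the $X_n$ form a stack. Apply Lemma 4 there. Finally apply Lemma 4 for $p\ge0$, prescribing the isotopy already constructed on $p=0$.

### 5.7. Eight

Take $\lambda>1$. On a section $\sigma_i$ across the $i$-th loop, let $x=0$ be the stable separatrix $s_i$, and let $x>0$ be the inner side. Let $q_1,q_2$ be the splitting parameters.

A point $x>0$ of $\sigma_i$ returns to $\sigma_i$ at $q_i+D(x)$. A point $x<0$ goes to the other section $\sigma_j$, at $q_j-D(-x)$. The four maps $D$ may differ, but all have exponent $\lambda$. They are contractions, so all cycles are hyperbolic. Let $r_i$ be the straightened coordinate of the $i$-th loop and its inner guests.

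**The quadrant $q_1,q_2\le0$.** The separatrix $s_i$ is reached only from inside the $i$-th loop. The walls are those of two separate loops. Keep $(r_1,r_2)$ fixed.

**The quadrant $q_1,q_2\ge0$.** Orbits with $x>0$ stay inside their loop. In the coordinates $-x$, the outer transitions are those of a lune with parameters $-q_1,-q_2\le0$. Use the isotopy of that quadrant from §5.6.

**The quadrant $q_1\le0\le q_2$.** Connections ending along $s_1$ are determined by $r_1$. Apart from the loop $q_2=0$, connections ending along $s_2$ satisfy $q_2=D(-z)$, where $z<0$ is an unstable trace on $\sigma_1$. There are three kinds.

- If $z=q_1$, the connection is a loop passing along both original loops. Call its wall $G$.
- If $z<q_1$, it is an outer guest. By the case $p\ge0$ of §5.6, these walls are disjoint and converge to $G$.
- If $q_1<z<0$, it is an inner guest of the first loop. Use the functions $z_n$ from the proof of Lemma 6. The graph $q_2=D(-z_n)$ coincides with $q_2=0$, with the wall of this guest, or with $G$, according to the value of $r_1$.

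All the functions $z$ are uniformly Lipschitz, and $D'$ is small. So each equation has a unique solution along a level curve of $r_1$. The solutions accumulate only on $G$, and together with $0$ they form a stack over $r_1$. Apply Lemma 4, prescribing on $q_1=0$ the isotopy from the previous quadrant.

The fourth quadrant is symmetric, and the four isotopies agree on the half-axes. This completes the proof of the Proposition. ∎

## 6. Proof of the Theorem

Let $\Gamma_t\subset B$ be the set of parameters at which $v_{t,b}$ has a degeneracy. The points of weight 2 of $V$ form a countable set, because they are isolated zeros of countably many systems of equations. Near any other point, by Section 3, the walls are disjoint $C^1$ surfaces that accumulate on at most one of them, and do so in $C^1$. Near such a point, any isotopy that takes $\Gamma_0$ onto $\Gamma_t$ preserves each wall, and so is admissible.

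Triangulate $B$ so finely that each closed triangle lies in a planar chart and in a neighborhood given by the Proposition. After a small perturbation, the vertices avoid $\Gamma_0$, while the edges avoid the points of weight 2 and are transversal to $\Gamma_0$. For boundary edges this is part of G1.

Around each edge take a thin rectangle with coordinates $(r,z)$, in which the edge is $r=0$. By transversality, the walls in this rectangle form a stack of disjoint graphs $z=g(t,r)$. Add two constant functions near the ends of the edge and apply Lemma 4. Together these isotopies give an admissible isotopy $k_t$ of a neighborhood of the 1-skeleton. It preserves every edge and is the identity near the vertices.

Fix a triangle $\Delta$, and let $h^\Delta_t$ be an admissible isotopy of a neighborhood of it. Choose a slightly smaller closed disc $\Delta'\subset\operatorname{int}\Delta$ whose boundary meets $\Gamma_0$ only along lines $r=r_0$ of the rectangles. In the collar $\Delta\setminus\operatorname{int}\Delta'$, the set $\Gamma_0$ is a compact family of disjoint arcs $z=g(0,r)$, $0\le r\le r_0$.

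Define an isotopy on the following compact connected set.

- Move $\Delta'$ by $h^\Delta_t$, and move $\partial\Delta$ by $k_t$.
- Move each collar arc onto the corresponding graph $z=g(t,r)$, affinely in $r$ between its two moved endpoints. Since $h^\Delta_t$ preserves each wall and is monotone along it, the moved arc meets $h^\Delta_t(\Delta')$ only at its endpoint.
- To ensure connectedness, add one arc crossing the collar near a vertex. Move it by an ambient isotopy that equals $h^\Delta_t$ on $\Delta'$ and is supported in $\operatorname{int}\Delta$. Such an isotopy exists by the isotopy extension theorem [EK].

By F5 this extends to the plane. The extension preserves $\Delta$, agrees with $k_t$ on $\partial\Delta$, and agrees with $h^\Delta_t$ on $\Delta'$. It takes the part of $\Gamma_0$ in the collar onto the part of $\Gamma_t$ in the moved collar. Hence it is admissible on $\Delta$.

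The isotopies of the finitely many triangles fit together into an admissible isotopy $h_t$ of $B$. By Lemma 3, $v_{t,h_t(b)}$ is orbitally topologically equivalent to $v_{0,b}$ for every $b$. By Lemma 2, this holds for a residual set of families $V$. ∎

## References

- [AAIS] V. Arnold, V. Afrajmovich, Yu. Ilyashenko, L. Shilnikov, *Bifurcation theory*, in Dynamical Systems V, Springer, 1994 (Russian original 1986).
- [ALGM] A. Andronov, E. Leontovich, I. Gordon, A. Maier, *Qualitative Theory of Second-Order Dynamical Systems*, Nauka, 1966.
- [C] C. Conley, *Isolated Invariant Sets and the Morse Index*, AMS, 1978.
- [D] A. Dorovskiy, *Bifurcations and structural stability of generic PC-HC families*, arXiv:2605.12636.
- [EK] R. Edwards, R. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).
- [F] R. Fedorov, *Upper bounds for the number of orbital topological types of planar polynomial vector fields modulo limit cycles*, Proc. Steklov Inst. Math. 254 (2006).
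- [GI] N. Goncharuk, Yu. Ilyashenko, *Large bifurcation supports*, arXiv:1804.04596.
- [GIS] N. Goncharuk, Yu. Ilyashenko, N. Solodovnikov, *Global bifurcations in generic one-parameter families with a parabolic cycle on $S^2$*, arXiv:1707.09779.
- [GK] N. Goncharuk, Yu. Kudryashov, *Families of vector fields with many numerical invariants*, arXiv:2003.01269.
- [GKS] N. Goncharuk, Yu. Kudryashov, N. Solodovnikov, *New structurally unstable families of planar vector fields*, arXiv:1908.02693.
- [I] Yu. Ilyashenko, *Germs of bifurcation diagrams and SN–SN families*, Chaos 31 (2021).
- [IKS] Yu. Ilyashenko, Yu. Kudryashov, I. Schurov, *Global bifurcations in the two-sphere: a new perspective*, Invent. Math. 213 (2018).
- [IS] Yu. Ilyashenko, N. Solodovnikov, *Global bifurcations in generic one-parameter families with a separatrix loop on $S^2$*, Mosc. Math. J. 18 (2018).
- [IY1] Yu. Ilyashenko, S. Yakovenko, *Finitely smooth normal forms of local families of diffeomorphisms and vector fields*, Russian Math. Surveys 46 (1991).
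- [IY2] Yu. Ilyashenko, S. Yakovenko, *Nonlinear Stokes phenomena in smooth classification problems*, Adv. Soviet Math. 14 (1993).
- [K] Yu. Kuznetsov, *Elements of Applied Bifurcation Theory*, Springer, 3rd ed., 2004.
- [KS] A. Kotova, V. Stanzo, *On few-parameter generic families of vector fields on the two-dimensional sphere*, AMS Transl. Ser. 2, 165 (1995).
- [MP] I. Malta, J. Palis, *Families of vector fields with finite modulus of stability*, Lecture Notes in Math. 898 (1981).
- [MV] D. Marín, J. Villadelprat, *Asymptotic expansion of the Dulac map and time for unfoldings of hyperbolic saddles: general setting*, J. Differential Equations 275 (2021).
- [OT] L. Oversteegen, E. Tymchatyn, *Extending isotopies of planar continua*, Ann. of Math. 172 (2010).
- [R] R. Roussarie, *Bifurcations of Planar Vector Fields and Hilbert's Sixteenth Problem*, Birkhäuser, 1998.
- [So] J. Sotomayor, *Generic one-parameter families of vector fields on two-dimensional manifolds*, Publ. Math. IHÉS 43 (1974).
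- [St] V. Starichkova, *Global bifurcations in generic one-parameter families on $S^2$*, Regul. Chaotic Dyn. 23 (2018).
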